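\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newcommand{\Real}{\mathbb R}
\newcommand{\Int}{\mathbb Z}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\re}{\mathop{\mathrm{Re}}\nolimits}
\newcommand{\im}{\mathop{\mathrm{Im}}\nolimits}
\newcommand{\tr}{\mathop{\mathrm{tr}}\nolimits}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\PF}{\noindent\textsc{Proof:\quad}}
\newcommand{\qed}{\mbox{\quad\rule[-1.5pt]{.4em}{1.5ex}}\par\vspace{2mm}}
\newtheorem{claim}{Claim}[section]
\newtheorem{prop}[claim]{Proposition}
\newtheorem{thm}[claim]{Theorem}
\newtheorem{lemma}[claim]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{\textbf{Localization at all energies in randomly deformed strips and tubes}}
\author{Claude}
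\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
{\small {\bf Abstract.} A local deformation of a Dirichlet strip, or of a tube in any dimension, is repeated along the axis with independent random amplitudes. We prove that the spectrum is then almost surely pure point at all energies, with exponentially decaying eigenfunctions, however weak the disorder is. The same holds for the continuum Anderson model in a strip or a cylinder, without a covering condition. Strong dynamical localization holds away from a discrete set of energies, and this set is empty if the deformation profile attains its maximum at a single point. The main step is deterministic: every energy outside that set lies in a spectral gap of some periodic arrangement of admissible amplitudes.}
\end{quote}

\section{Introduction}

A single bulge on a hard-wall strip binds a particle. For a gentle deformation with profile $\lambda v$ the binding energy was found by Bulla \emph{et al.}~\cite{BGRS}. Borisov, Exner, Gadyl'shin and Krej\v{c}i\v{r}\'{\i}k \cite{BEGK} extended the result to layers and computed the next term of the expansion. One such imperfection leaves the continuous spectrum in place. A real wire has imperfections along its whole length, and physicists have long expected that it then has \emph{only} bound states, whatever the energy and the strength of the disorder \cite{Th}.

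This is a theorem when the number of transverse modes is finite. On the line it goes back to \cite{GMP}; see \cite{DSS} for alloy-type potentials. For lattice strips see \cite{KLS,MS}, and for some finite systems of ordinary differential equations see \cite{Bo1}. The proofs for several modes rest on the theory of products of random symplectic matrices \cite{GM}.

A true strip has infinitely many coupled modes. Its transfer operator would have to solve an ill-posed Cauchy problem, so that theory does not apply. Kleespies and Stollmann \cite{KS} proved localization for strips with a random boundary near the bottom of the spectrum. Borisov and Veseli\'c \cite{BV} studied the low-lying spectrum of weakly disordered waveguides, and random Robin conditions are considered in the recent preprint \cite{Rob}. To the best of our knowledge, localization at all energies has remained open both for random boundaries and for the Anderson model in the continuous strip; for the latter problem see the survey \cite{Bo2}.

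The aim of this paper is to solve both problems. Let $d\ge2$, and let $S\subset\Real^{d-1}$ be a bounded connected open set with smooth boundary. Put $\Omega_0=\Real\times S$, with cells $C_k=(k,k+1)\times S$. We consider two operators $H_\omega$.
\begin{description}
\item[(D)] The Dirichlet Laplacian in
$$
\Omega_\omega=\Big\{(x,u):\ u\in\Big(1-\sum_{k\in\Int}\omega_k v(x-k)\Big)S\Big\}.
$$
Here $0\le v\in C_0^\infty(0,1)$, $v\ne0$, and $u\cdot n\ge0$ on $\partial S$, where $n$ is the outer normal. The amplitudes, which may have either sign, belong to $\cJ=(-\infty,1/\max v)$. For $S=(0,1)$ this is the one-sided deformation of \cite{BGRS,BEGK}, repeated in each cell.
\item[(P)] The Dirichlet operator $-\Delta+V_0+\sum_k\omega_kv(x-k,u)$ in $\Omega_0$. Here $V_0$ is real, bounded and $1$-periodic in $x$. The function $v\ge0$ is bounded, vanishes outside $C_0$, and is positive on some nonempty open set. We put $\cJ=\Real$.
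\end{description}
In both cases the $\omega_k$ are independent and have a common bounded density with compact support $\Sigma\subset\cJ$. Note that $\Sigma$ has no isolated points.

Our main result is Theorem~\ref{main}: \emph{almost surely the whole spectrum of $H_\omega$ is pure point, and all the eigenfunctions decay exponentially.} Moreover, if $\chi_a$ is the indicator function of the $a$-th cell, then
\begin{equation}\label{dyn}
\Ex\sup_{|F|\le1}\big\|\chi_aF(H_\omega)1_I(H_\omega)\chi_b\big\|
\le C_{I,\zeta}\,e^{-|a-b|^\zeta},\qquad 0<\zeta<1,
\end{equation}
for every compact interval $I$ which avoids a discrete non-random set $\cE$. The supremum is over Borel functions, and so includes $F(E)=e^{-itE}$. The set $\cE$ is empty under the following \emph{blocking condition}:
\begin{description}
\item[(B)] In case (D), the set where $v$ attains its maximum is connected. In case (P), the set $\{v>0\}$ is a slab $(\alpha,\beta)\times S$.
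\end{description}

The proof has two parts. In Sec.~3 we show that each $E\notin\cE$ lies in a gap of some periodic configuration with amplitudes in $\Sigma$. Otherwise, a periodic configuration with the fewest propagating waves has a channel which no defect can reflect. This property persists for complex amplitudes. It then makes $E$ an eigenvalue of a fixed operator with gain on one half-axis and loss on the other, and the real eigenvalues of that operator are isolated. In Sec.~4 we prove a bound on the Green function which is uniform in the length of the sample. With this bound, one long and nearly periodic stretch, however improbable, suffices to start the decay.

Several ingredients have antecedents. The definiteness of the flux in Sec.~3 is in the spirit of Krein's stability theory \cite{YS}. Opening gaps by long-period perturbations is a familiar device in one dimension, see \cite{Av}. The combination of an a priori bound with a finite-volume criterion comes from the fractional moment method \cite{ASFH,AENSS}. Unique continuation was used to remove the covering condition from Wegner estimates in \cite{CHK}, and our passage from a fixed energy to an interval is modelled on \cite{ETV}. We do not treat sign-changing or overlapping profiles, singular distributions, or layers with two unbounded directions.

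\section{Deformed strips and tubes}

\subsection{The straightening transformation}

In case (D) we straighten a cell with amplitude $s$ by the map $(x,u)\mapsto(x,h(x)u)$, $h=1-sv$, as in \cite{BGRS,BEGK}. The quadratic form of $-\Delta-E$ on this cell becomes
$$
f_{s,E}[\psi]=\int_{C_0}\Big(\big|\partial_x\psi-\tfrac{h'}{h}\,u\cdot\nabla_u\psi\big|^2
+h^{-2}|\nabla_u\psi|^2-E|\psi|^2\Big)h^{d-1}\,dx\,du .
$$
In case (P) we put $f_{s,E}[\psi]=\int_{C_0}\big(|\nabla\psi|^2+(V_0+sv-E)|\psi|^2\big)$. In both cases the form of $H_\omega-E$ is the sum of the forms $f_{\omega_k,E}$, translated to the cells $C_k$, and its domain is $H_0^1(\Omega_0)$. The Hilbert space is $L^2(\Omega_0,\rho)$, with $\rho=h^{d-1}$ or $\rho=1$ respectively.

The coefficients are real for $s\in\cJ$. They extend holomorphically to a connected complex neighbourhood $\cU$ of $\cJ$, which we choose so that the principal coefficient matrix has positive definite real part. We write $f'_{s,E}=\partial_sf_{s,E}$.

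By a \emph{solution} on a stretch of consecutive cells we mean a weak solution of the corresponding homogeneous equation which vanishes on the lateral boundary. Nothing is imposed on the two end faces unless we say so. Put
$$
\|\psi\|_k=\|\psi\|_{L^2(C_k)},\qquad
N_k(\psi)=\|\psi\|_{k-1}^2+\|\psi\|_k^2+\|\psi\|_{k+1}^2 .
$$
We will use the following standard facts. In both of them the energy is real and may depend on the cell.

\emph{Unique continuation.} If the amplitudes are real, a solution which vanishes on an open set vanishes identically. Indeed, in the original coordinates it solves a Schr\"odinger equation with a bounded potential in a connected domain.

\emph{Compactness.} Let the amplitudes and energies range over compact subsets of $\cU$ and $\Real$. Solutions on three cells satisfy Caccioppoli's inequality $\|\psi\|^2_{H^1(C_k)}\le CN_k(\psi)$. A sequence of solutions with $N_k$ bounded has a subsequence converging in $H^1(C_k)$ to a solution of a limiting equation. To see this, use Rellich's theorem and then Caccioppoli's inequality for the difference from the limit. The same holds if a neighbouring cell is replaced by the Dirichlet condition on the common face; we then extend $\psi$ by zero.

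\subsection{Monotonicity and flux}

\begin{lemma}\label{mono}
If $s\in\cJ$, $E\in\Real$, and $\psi\in H^1(C_0)$ is a nonzero solution on $C_0$, then $f'_{s,E}[\psi]>0$.
\end{lemma}
\PF In case (P) the derivative is $\int v|\psi|^2$, and unique continuation applies. In case (D) return to the original coordinates, and let $X=(0,-vu/h)$ be the velocity field of the deformation. It vanishes near the end faces. Differentiating the form and using $-\Delta\psi=E\psi$, we get Hadamard's formula
\begin{align*}
f'_{s,E}[\psi]&=\int\mathrm{div}\Big(X\big(|\nabla\psi|^2-E|\psi|^2\big)-2\re\big[(X\cdot\nabla\bar\psi)\nabla\psi\big]\Big)\\
&=-\int_{\rm wall}(X\cdot n)\,|\partial_n\psi|^2 .
\end{align*}
We have $X\cdot n\le0$, with strict inequality on an open piece of the wall. By Holmgren's theorem $\partial_n\psi$ cannot vanish on that piece.\qed

For a solution with possibly complex amplitudes, define the \emph{flux} through the face $x=k$ by
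$$
J_k=\im f_{\omega_{k-1},E}[\psi,(x-k+1)\psi]=-\im f_{\omega_k,E}[\psi,(k+1-x)\psi].
$$
The two expressions agree by the equation. Hence
\begin{equation}\label{balance}
J_{k+1}-J_k=\im f_{\omega_k,E}[\psi].
\end{equation}
In particular, the flux is constant along a stretch with real amplitudes. There it equals $\im\int\theta'(x)\bar\psi\,\partial_x\psi$ in the original coordinates, for any $\theta$ which passes from $0$ to $1$ within the stretch. The next lemma says that a small imaginary part of the amplitude acts as a gain or a loss.

\begin{lemma}\label{obs}
Let $K\subset\cJ$ and $I\subset\Real$ be compact, and let $\varepsilon>0$. There are $C_\varepsilon\ge1$ and $\kappa_\varepsilon\in(0,1)$ with the following property. Suppose that $\psi$ is a solution on the cells $k-1,k,k+1$, with $E\in I$ and with amplitudes within $\kappa_\varepsilon$ of $K$. If $\im\omega_k\neq0$, then
\begin{equation}\label{obs-eq}
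\|\psi\|_k^2\le C_\varepsilon\,\frac{J_{k+1}-J_k}{\im\omega_k}+\varepsilon N_k(\psi).
\end{equation}
\end{lemma}
\PF For amplitudes in $K$ there is a $C_\varepsilon$ such that
\begin{equation}\label{obs-real}
\|\psi\|_k^2\le C_\varepsilon f'_{\omega_k,E}[\psi]+\tfrac\varepsilon2N_k(\psi).
\end{equation}
If $\varepsilon N_k\ge2\|\psi\|_k^2$, this is clear from Lemma~\ref{mono}. The other solutions, normalized by $\|\psi\|_k=1$, form a precompact set in $H^1(C_k)$, on which $f'$ is bounded away from zero by the same lemma.

Suppose that (\ref{obs-eq}) fails with this $C_\varepsilon$ for a sequence of solutions with $N_k=1$ whose amplitudes approach $K$. We have $\kappa^{-1}\im f_{s+i\kappa,E}\to f'_{s,E}$ as $\kappa\to0$, locally uniformly in $s$ and $E$. By (\ref{balance}) and compactness, a limit of the sequence violates (\ref{obs-real}).\qed

\section{Periodic deformations with a prescribed gap}

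A \emph{word} is a finite sequence of amplitudes, called its letters. Let $H_w$ be the operator obtained by repeating a real word $w$ periodically. We define
\begin{equation}\label{exc}
\cE=\bigcap_w\sigma(H_w),
\end{equation}
where $w$ runs over all words with letters in $\Sigma$. Until Theorem~\ref{gap} we fix an energy $E\in\cE$.

\subsection{The transfer through a defect}

Call a solution on $\Omega_0$ \emph{tempered} if $\|\psi\|_k$ grows at most polynomially in $|k|$. Let $\nu(w)$ be the dimension of the space $\cC$ of tempered solutions for $H_w-E$. Denote by $P:H_0^1\to H^{-1}$ the operator of the corresponding form.

We recall what Floquet theory gives, cf.~\cite{Ku}. The fibres of $P$ form an analytic Fredholm family of index zero in the quasimomentum. If they are all singular, then $\nu(w)=\infty$. Otherwise the singular quasimomenta are isolated. For small $\delta>0$ the Gelfand transform then provides bounded inverses of $P$,
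$$
R_\pm:\ e^{\pm\delta x}H^{-1}\to e^{\pm\delta x}H_0^1 .
$$
Thus, for compactly supported $h$, the function $R_+h$ decays exponentially to the left and $R_-h$ to the right. Their difference is a sum of residues at real quasimomenta, and lies in a fixed finite-dimensional subspace of $\cC$. Each $c\in\cC$ equals $(R_+-R_-)[P,\theta]c$, where $\theta(x)$ is a smooth step from $0$ to $1$. So $\nu(w)<\infty$ in this case.

This second case occurs for some one-letter word $s\in\Sigma$. Indeed, by Lemma~\ref{mono} the eigenvalues of the cell with periodic boundary conditions have nonzero derivatives in $s$. Hence $E$ is one of them for only finitely many $s\in\Sigma$.

We now fix a word $w$ with letters in $\Sigma$ for which $\nu=\nu(w)$ is \emph{minimal}, and denote its length by $p$. Since $E\in\cE$, we have $0<\nu<\infty$. The shift $(Mc)(x,u)=c(x+p,u)$ acts on $\cC$, and its eigenvalues have modulus one.

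A \emph{defect} is a word $g\in\cU^{mp}$, $m\ge1$, which replaces the letters of the periodic configuration in the cells $0,\dots,mp-1$. It gives an operator $P+D_g$, where $D_g$ is supported in these cells. This operator is elliptic and equals $P$ outside a bounded set, so it is Fredholm on both weighted spaces. We call $g$ \emph{regular} if it is invertible on both. The trivial defect $w^m$ is regular. Hence the regular defects form the complement of a proper analytic subset of $\cU^{mp}$, which is open, dense and connected.

For regular $g$ and $c\in\cC$ put
\begin{equation}\label{tau}
h=(1+D_gR_+)^{-1}D_gc,\qquad \tau(g)c=c-(R_+-R_-)h .
\end{equation}
Then $h$ is supported in the defect, and
\begin{equation}\label{psic}
\psi_c=c-R_+h=\tau(g)c-R_-h
\end{equation}
solves $(P+D_g)\psi_c=0$, with $h=D_g\psi_c$. Up to exponentially small terms, $\psi_c$ equals $c$ on the far left and $\tau(g)c$ on the far right.

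The matrix $\tau(g)$ is holomorphic in $g$. It is invertible: if $\tau(g)c=0$, then $\psi_c\in e^{-\delta x}H^1_0$, so $\psi_c$, $h$ and $c$ all vanish. The flux defines a Hermitian form $j$ on $\cC$. By (\ref{balance}) it is preserved by $M$, and by $\tau(g)$ when $g$ is real.

Let $\cS$ be the semigroup generated by $M$, $M^{-1}$, and the matrices $\tau(g)$ of all regular defects with letters in $\Sigma$.

\begin{lemma}\label{trace}
$|\tr T|\le\nu$ for all $T\in\cS$.
\end{lemma}
\PF Write $T=T(0)$, where
$$
T(N)=M^{N+n_{r-1}}\tau(g_{r-1})\cdots M^{N+n_0}\tau(g_0).
$$
Extend $g_i$ and $n_i$ to $r$-periodic sequences. For large $N$ place the defect $g_i$ at $x_i$, where $x_0=0$ and $x_{i+1}-x_i=(N+n_i)p$. This is a periodic configuration with letters in $\Sigma$. Its operator has the form $P+\sum_iD_i$.

Let $\psi$ be a tempered solution for this configuration, and put $h_i=D_i\psi$. The functions
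$$
\tilde c_i=\psi+\sum_{l\ge i}R_+h_l+\sum_{l<i}R_-h_l
$$
are well defined, tempered, and annihilated by $P$. Thus they belong to $\cC$, and they satisfy
\begin{gather*}
\tilde c_{i+1}=\tilde c_i-(R_+-R_-)h_i,\\
(1+D_iR_+)h_i=D_i\Big(\tilde c_i-\sum_{l>i}R_+h_l-\sum_{l<i}R_-h_l\Big).
\end{gather*}
Put $c_i=\tilde c_i(\cdot+x_i)$ and $e_i=\sum_{l\ne i}e^{-\delta N|l-i|/2}\|h_l\|_{H^{-1}}$. Comparison with (\ref{tau}) gives
\begin{equation}\label{orbit}
\|h_i\|\le C(\|c_i\|+e_i),\qquad
c_{i+1}=M^{N+n_i}\big(\tau(g_i)c_i+\mathcal O(e_i)\big),
\end{equation}
with constants independent of $N$ and $i$.

Let $A$ and $B$ be the suprema over $i$ of $N^{-(\nu+1)|i|}\|c_i\|$ and $N^{-(\nu+1)|i|}\|h_i\|$. They are finite because $\psi$ is tempered. We use the recursion in (\ref{orbit}) forwards for $i\ge0$ and backwards for $i<0$. Since $\|M^{\pm N}\|\le CN^{\nu-1}$, we obtain, as $N\to\infty$,
$$
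B\le CA+o(1)B,\qquad A\le\|c_0\|+o(1)(A+B).
$$
Hence $A+B\le C\|c_0\|$, and the linear map $\psi\mapsto c_0$ is injective. By the minimality of $\nu$ it is onto $\cC$.

The matrix $c_0\mapsto c_r$ therefore represents the shift by one period on the tempered solutions of the new configuration, so its eigenvalues have modulus one. By (\ref{orbit}) it differs from $T(N)$ by $\mathcal O(N^Ce^{-\delta N/2})$. It follows that $\limsup_{N\to\infty}|\tr T(N)|\le\nu$.

On the other hand, $\tr T(N)=\sum_lq_l(N)z_l^N$ for all $N\in\Int$, with polynomials $q_l$ and distinct $z_l$ of modulus one. Boundedness forces the $q_l$ to be constant, as one sees from the mean square of the terms of highest degree. There is a sequence $N\to\infty$ along which all $z_l^N\to1$. This gives $|\tr T(0)|\le\nu$.\qed

\subsection{A reflectionless channel}

\begin{prop}\label{channel}
There is a subspace $\cW\ne\{0\}$ of $\cC$ on which $j$ is positive definite, and which is invariant under $M$ and under $\tau(g)$ for every regular defect $g$, real or complex.
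\end{prop}
\PF Let $\cW$ be a minimal nonzero $\cS$-invariant subspace. The map $\cW\to\cC/\cW$ induced by $\tau(g)$ is holomorphic in $g$. It vanishes at all points of $\Sigma^{mp}$ near $w^m$. Since $\Sigma$ has no isolated points, it vanishes in a neighbourhood of $w^m$, and hence for all regular $g$.

The form $j$ is not identically zero on $\cW$. Indeed, let $0\ne c\in\cW$, and let $g$ be the word $w$ with its first letter $s$ replaced by $s+i\kappa$. By (\ref{balance}),
$$
j(\tau(g)c)-j(c)=\im f_{s+i\kappa,E}[\psi_c]=\kappa f'_{s,E}[c]+o(\kappa).
$$
For small $\kappa\neq0$ this is nonzero, by unique continuation and Lemma~\ref{mono}. The kernel of the form $j|_\cW$ is $\cS$-invariant, so it is trivial. Consequently $|\det T|_\cW|=1$ for $T\in\cS$.

By Lemma~\ref{trace}, applied to the powers of $T$, each $T\in\cS$ has spectral radius at most one. So the traces of the restrictions $T|_\cW$ are bounded too. By Burnside's theorem the irreducible semigroup $\cS|_\cW$ contains a basis $\{T_l\}$ of $\mathrm{End}\,\cW$. The numbers $\tr(T|_\cW T_l)$ are bounded, and therefore $\cS|_\cW$ is bounded.

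Its closure is a compact subsemigroup of $GL(\cW)$, hence a compact group, and so it preserves a scalar product. By Schur's lemma $j|_\cW$ is a nonzero real multiple of this scalar product. If the multiple is negative, we replace $\cW$ by its complex conjugate. This is again a minimal invariant subspace, because the coefficients are real, and the flux on it has the opposite sign.\qed

Since $M$ is unitary on $(\cW,j)$, we also have
\begin{equation}\label{bounded}
\sup_k\|c\|_k^2\le Cj(c),\qquad c\in\cW .
\end{equation}

\subsection{Gain and loss}

Fix $s_0\in\Sigma$. For $\kappa>0$ and a word $g$ with letters in $\cJ$, possibly empty, consider the configuration
$$
\dots,\ s_0+i\kappa,\ s_0+i\kappa,\ \ g,\ \ s_0-i\kappa,\ s_0-i\kappa,\ \dots
$$
Let $L_{\kappa,g}(E):H_0^1(\Omega_0)\to H^{-1}(\Omega_0)$ be the operator of its form. It does not involve the word $w$.

For each compact interval $I$ there is a $\kappa_0>0$, independent of $g$, such that $L_{\kappa,g}(E')$ is Fredholm for all $E'\in I$ and $0<\kappa\le\kappa_0$. To see this, consider a constant configuration $s_0\pm i\kappa$. A Bloch solution with real quasimomentum has $J_{k+1}=J_k$ and $N_k=3\|\psi\|_k^2$, so it vanishes by Lemma~\ref{obs} with $\varepsilon=1/6$. The two periodic operators are thus invertible. Their inverses, glued to a local parametrix, give a parametrix of $L_{\kappa,g}(E')$.

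\begin{lemma}\label{kernel}
If $E\in\cE\cap I$, then $\ker L_{\kappa,g}(E)\ne\{0\}$ for every $g$ and every $\kappa\in(0,\kappa_0]$.
\end{lemma}
\PF The kernel of an analytic Fredholm family has its minimal dimension outside a discrete set. It is therefore enough to treat all sufficiently small $\kappa$, where the smallness may depend on $E$ and $g$.

Take the defect $(s_0+i\kappa)^N\,g\,(s_0-i\kappa)^{N'}$, with $N\le N'<N+p$ chosen so that its length is a multiple of $p$. Change its letters by at most $N^{-2}$ to make it regular. Proposition~\ref{channel} gives a nonzero solution $\psi_N$ which is asymptotic to some $c_-\in\cW$ on the left and to some $c_+\in\cW$ on the right. It is bounded, and we normalize it by $\sup_k\|\psi_N\|_k=1$.

Let $\theta$ be a step placed just to the right of the defect. Then $\theta\psi_N=R_+[P,\theta]\psi_N=c_++R_-[P,\theta]\psi_N$. The same argument applies on the left. Hence, in a cell at distance $l$ outside the defect,
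\begin{equation}\label{tail}
\|\psi_N-c_\pm\|_k\le Ce^{-\delta l},
\end{equation}
where $C$ is independent of $N$ and $\kappa$.

Let $\varepsilon\le1/6$ and $\kappa<\kappa_\varepsilon$, where the set $K$ of Lemma~\ref{obs} contains $\Sigma$ and the letters of $g$. Let $J$ be the flux of $\psi_N$ at the left end of $g$. Summing (\ref{obs-eq}) over the gain cells, or over the loss cells, we get
\begin{equation}\label{sum}
\tfrac12\sum_k\|\psi_N\|_k^2+C_\varepsilon\kappa^{-1}j(c_\mp)
\le C_\varepsilon\kappa^{-1}J+2\varepsilon+o(1),\qquad N\to\infty .
\end{equation}
The term $o(1)$ accounts for the changes of the letters. Now translate so that $g$ stays in a fixed position, and pass to a subsequence which converges on every cell. The flux $J$ is bounded and $j(c_\pm)\ge0$. By (\ref{sum}) the limit is square integrable, so it belongs to $\ker L_{\kappa,g}(E)$.

It remains to show that the limit is nonzero when $\kappa$ is small. If it is zero, then $J\to0$. For large $N$, (\ref{sum}) then gives $j(c_\pm)\le3\varepsilon$, and we have $\|\psi_N\|_k^2\le5\varepsilon$ in every cell of the defect. Let $\varepsilon$ be small. By (\ref{bounded}) and (\ref{tail}), the value $\|\psi_N\|_k=1$ must be attained within a fixed distance of one end of the defect.

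Suppose this happens for a sequence $\kappa\to0$. Then we can let $\varepsilon\to0$ as well, and pass to a limit near that end. We obtain a solution with real amplitudes which has norm one on some cell and vanishes on another. This contradicts unique continuation.\qed

We can now state the deterministic part of the result.

\begin{thm}\label{gap}
The set $\cE$ defined by (\ref{exc}) has finitely many points in every bounded interval. Under condition {\rm(B)} it is empty.
\end{thm}
\PF Take the empty word $g$, and an interval $I=[E_-,E_+]$ with $E_-$ so negative that the form of $L_{\kappa,g}(E_-)$ is coercive for small $\kappa$. Fix a small $\kappa>0$. By the analytic Fredholm theorem, $L_{\kappa,g}(E)$ is invertible for all but finitely many $E\in I$. Lemma~\ref{kernel} gives the first assertion.

Assume (B), and suppose that $E\in\cE$. Place $g=(s_0,s,s_0)$ in the cells $-1,0,1$, and let $s$ tend to the right endpoint of $\cJ$. On these three cells we use the original coordinates. Let $0\ne\psi\in\ker L_{\kappa,g}(E)$, and let $J$ be its flux through $g$. Summing (\ref{obs-eq}) with $K=\{s_0\}$ we obtain, for $\varepsilon\le1/6$ and $\kappa<\kappa_\varepsilon$,
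\begin{equation}\label{outer}
\tfrac12\sum_{|k|\ge2}\|\psi\|_k^2\le2C_\varepsilon\kappa^{-1}|J|
+\varepsilon\big(\|\psi\|_{-1}^2+\|\psi\|_1^2\big).
\end{equation}
In particular $\psi$ is not zero on the five central cells, and we normalize its $L^2$ norm there to one. Caccioppoli's inequality bounds $\int|\nabla\psi|^2$ over the three central cells, uniformly in $s$ and $\kappa$. In case (P) it also bounds $s\int v|\psi|^2$.

These bounds imply $|J|\le\beta(s)$, where $0<\beta(s)\to0$ and $\beta$ is independent of $\kappa$. We use the formula $J=\im\int\theta'\bar\psi\,\partial_x\psi$. In case (P), let $\theta'$ be supported in the slab. There $\psi\to0$ in $L^2$, uniformly, by the bounds just obtained and Rellich's theorem. In case (D), put $t=1-s\max v$. On an interval of length $\sqrt t$ around a maximum point of $v$ the cross-section has diameter $\mathcal O(t)$. We let $\theta'$ be supported there, and the transverse Poincar\'e inequality gives $|J|\le C\sqrt t$.

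Now choose $\kappa=\beta(s)^{1/2}$, which Lemma~\ref{kernel} permits. By (\ref{outer}), $\psi\to0$ on the cells $|k|\ge2$. Extend $\psi$ by zero outside the tube. Along a subsequence it converges in $L^2$ to a function of norm one.

In case (P) this limit vanishes on the slab. In case (D) it vanishes outside the limiting tube, which is pinched over the set where $v$ is maximal. By (B), the remaining region has exactly two components. In each of them the limit is a solution with real coefficients which vanishes on a whole cell. So the limit is zero, a contradiction.\qed

\section{Localization}

Let $\Lambda$ be a finite stretch of $|\Lambda|$ cells, and let $H_\Lambda$ be the restriction of $H_\omega$ with Dirichlet conditions on the end faces. It depends only on the amplitudes in $\Lambda$. For sets of cells $X,Y\subset\Lambda$ put
$$
G_\Lambda(X,Y)=\|\chi_X(H_\Lambda-E)^{-1}\chi_Y\| .
$$

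\subsection{The a priori bound}

\begin{prop}\label{apriori}
Let $I$ be compact. Let the amplitudes have any joint law on $\Sigma^\Lambda$ such that each of them, conditioned on all the others, has a density bounded by $D$. Then for $E\in I$, $t\ge1$ and $0<\eta\le1$,
\begin{gather}
\Prob\{G_\Lambda(X,Y)>t\}\le CD\,|X\cup Y|\,t^{-1},\label{weak}\\
\Ex\tr\big(\chi_k1_{(E-\eta,E+\eta)}(H_\Lambda)\big)\le CD\eta .\label{wegner}
\end{gather}
The constant $C$ depends only on the model and on $I$.
\end{prop}
\PF Let $W=\sum_kW_k\chi_k$ with $0<W_k\le1$. Consider the eigenvalue problem
$$
(H_\Lambda-E)\varphi_i=\lambda_iW\varphi_i,\qquad(W\varphi_i,\varphi_l)=\delta_{il},
$$
and put $n_k=\Ex\sum_{|\lambda_i|<\eta}\|\varphi_i\|_k^2$. These numbers are finite and do not depend on the choice of the eigenbasis. We claim that
\begin{equation}\label{rec}
n_k\le CD\eta+\tfrac16(n_{k-1}+n_k+n_{k+1}),
\end{equation}
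with $C$ independent of $W$ and $\Lambda$.

Fix $k$ and all amplitudes except $s=\omega_k$, and let $s$ range over the convex hull of $\Sigma$. After multiplication by $\rho^{1/2}$ we have a self-adjoint analytic family of type (B) with compact resolvent. So the $\lambda_i(s)$ and $\varphi_i(s)$ can be chosen analytic \cite[Chap.~VII]{Ka}. In the cell $l$, the function $\varphi_i$ is a solution with energy $E+\lambda_iW_l$.

Call a pair $(i,s)$ \emph{good} if $|\lambda_i(s)|<1$ and $0<N_k(\varphi_i(s))\le6\|\varphi_i(s)\|_k^2$. The pairs which are not good contribute at most the last term of (\ref{rec}). For good pairs, the restrictions to $C_k$ of $\varphi_i/\|\varphi_i\|_k$ lie in a fixed precompact subset of $H^1(C_k)$. By Lemma~\ref{mono},
\begin{equation}\label{speed}
\lambda_i'(s)=f'_{s,E+\lambda_iW_k}[\varphi_i]\ge c\|\varphi_i\|_k^2 .
\end{equation}

Next we show that the number of good pairs with a given value $\lambda_i(s)=\lambda$ is bounded by a constant. Put $E'=E+\lambda W_k$, and let
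$$
q_{s,s'}=\frac{f_{s,E'}-f_{s',E'}}{s-s'},\qquad q_{s,s}=f'_{s,E'}.
$$
These forms on $H^1(C_k)$ depend continuously on $(s,s',E')$. For two distinct pairs $(i,s)$ and $(l,s')$ with the value $\lambda$ we have
\begin{equation}\label{orth}
q_{s,s'}[\varphi_i(s),\varphi_l(s')]=0 .
\end{equation}
If $s\ne s'$, this follows by testing each eigenvalue equation with the other eigenfunction and subtracting. If $s=s'$, it follows by differentiating the equation for $\varphi_i$ and testing with $\varphi_l$.

By (\ref{speed}) and (\ref{orth}), the points $(s,\varphi_i/\|\varphi_i\|_k)$ belonging to distinct good pairs are uniformly separated in $\Real\times H^1(C_k)$. They lie in a fixed precompact set, so their number is bounded. Now (\ref{speed}) and the change of variables $s\mapsto\lambda_i(s)$ give
$$
\int\sum_{i:\ (i,s)\ \mathrm{good},\ |\lambda_i|<\eta}\|\varphi_i(s)\|_k^2\,ds
\le c^{-1}\int_{-\eta}^{\eta}\#\{\text{good }(i,s):\lambda_i(s)=\lambda\}\,d\lambda\le C\eta .
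$$
This proves (\ref{rec}).

Taking the maximum over $k$ in (\ref{rec}), we get $n_k\le2CD\eta$. For $W=1$ this gives (\ref{wegner}). In general, the normalization of the $\varphi_i$ yields
$$
\Prob\{\min_i|\lambda_i|<\eta\}\le C\sum_kW_kn_k\le CD\eta\sum_kW_k .
$$
Finally, $\|W^{1/2}(H_\Lambda-E)^{-1}W^{1/2}\|=1/\min_i|\lambda_i|$. We obtain (\ref{weak}) by taking $W_k=1$ on $X\cup Y$ and $W_k=|\Lambda|^{-1}$ elsewhere.\qed

\subsection{The decay of the Green function}

Let $\partial_-\Lambda$ and $\partial_+\Lambda$ be the first three and the last three cells of $\Lambda$. Let $\partial\Lambda$ be their union, and put $G(\Lambda)=G_\Lambda(\partial_-\Lambda,\partial_+\Lambda)$. If $\psi$ is a solution in $\Lambda$ and $X\subset\Lambda\setminus\partial\Lambda$, then
\begin{equation}\label{gri}
\|\chi_X\psi\|\le C\,G_\Lambda(X,\partial\Lambda)\,\|\chi_{\partial\Lambda}\psi\| .
\end{equation}
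Indeed, let $\theta$ be a cutoff which varies only in the middle cells of $\partial_\pm\Lambda$, and let $\varphi=(H_\Lambda-E)^{-1}\chi_X\psi$. Writing $f$ for the total form, we have $\|\chi_X\psi\|^2=f[\theta\psi,\varphi]-f[\psi,\theta\varphi]$. The right side is an integral over the support of $\theta'$, and Caccioppoli's inequality applies to both functions. If $\psi$ vanishes on one end face, no cutoff is needed there, and that end can be omitted from $\partial\Lambda$.

Suppose that $\Lambda$ is divided into consecutive stretches $\Lambda_1,\dots,\Lambda_r$ of at least six cells each. Applying the one-sided form of (\ref{gri}) twice at each junction, we get
\begin{equation}\label{product}
G(\Lambda)\le\prod_{i=1}^rG(\Lambda_i)\prod_{i=1}^{r-1}Z_i,\qquad
Z_i=C\,G_{\Lambda_1\cup\dots\cup\Lambda_{i+1}}(\partial_+\Lambda_i,\partial_-\Lambda_{i+1}).
\end{equation}
The factors $G(\Lambda_i)$ are independent. By (\ref{weak}), each factor in (\ref{product}) exceeds $t$ with probability at most $C/t$.

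From now on $I$ is a compact interval disjoint from $\cE$.

\begin{lemma}\label{barrier}
$G(\Lambda)\to0$ in probability as $|\Lambda|\to\infty$, uniformly in $E\in I$.
\end{lemma}
\PF By compactness it suffices to work near one point $E_0\in I$. Choose a word $w$ with letters in $\Sigma$ such that $E_0\notin\sigma(H_w)$. The form of $H_w-E_0$ is invertible from $H^1_0$ to $H^{-1}$. If $\eta$ and $\gamma$ are small, it remains uniformly invertible when the energy and all the amplitudes are changed by at most $\eta$, and it is conjugated by $e^{\gamma|x-a|}$. We also take $\eta$ so small that every interval of length $2\eta$ has probability at most $1/2$.

Call a stretch $B$ of $2l$ cells a \emph{barrier} if its amplitudes are within $\eta$ of the first $2l$ letters of $www\dots$. Let $|E-E_0|\le\eta$. Cutting off a solution in a barrier and applying the conjugated inverse, we see that its norm on the six central cells is at most $Ce^{-\gamma l}\|\chi_{\partial B}\psi\|$.

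Mark as many disjoint stretches of $2l$ cells in $\Lambda\setminus\partial\Lambda$ as possible. For fixed $l$, the probability that one of them is a barrier tends to one as $|\Lambda|\to\infty$. Condition on the event that a given marked stretch $B$ is the first barrier. Given all the other amplitudes, each $\omega_k$ then has its original law, or this law restricted to the $\eta$-neighbourhood of a letter of $w$, or to the complement of such a neighbourhood. Thus Proposition~\ref{apriori} applies, with $D$ independent of $l$, $B$ and $\Lambda$.

Let $\Lambda'$ be the part of $\Lambda$ to the left of the midpoint of $B$. By (\ref{gri}) and the estimate in the barrier,
$$
G(\Lambda)\le C\,G(\Lambda')\,G_\Lambda(\partial_+\Lambda',\partial_+\Lambda)
\le Ce^{-\gamma l}\,G(\Lambda')\,G_\Lambda(\partial B,\partial_+\Lambda).
$$
By (\ref{weak}), the conditional probability that $G(\Lambda)>e^{-\gamma l/2}$ is at most $Ce^{-\gamma l/4}$. Let first $|\Lambda|\to\infty$ and then $l\to\infty$.\qed

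\begin{prop}\label{decay}
For each $\zeta\in(0,1)$ there is a $\gamma>0$ such that, for all $E\in I$ and all sufficiently large $|\Lambda|$,
$$
\Prob\big\{G(\Lambda)>e^{-\gamma|\Lambda|}\big\}\le e^{-|\Lambda|^\zeta}.
$$
\end{prop}
\PF By (\ref{weak}) there is an $A>0$ such that $\Ex\log^+Z_i\le A/4$ for every subdivision. Put $Y_i=\max\{\log G(\Lambda_i),-A-3\}$. These variables have uniformly bounded second moments. By Lemma~\ref{barrier} there is an $n_0$ such that $\Ex Y_i\le-A-2$ whenever $|\Lambda_i|\ge n_0$.

Divide $\Lambda$ into $r$ stretches with lengths between $n_0$ and $2n_0$. By Markov's inequality, $\sum\log^+Z_i\le Ar$ with probability at least $3/4$. By Chebyshev's inequality, $\sum Y_i\le-(A+1)r$ with probability at least $3/4$ when $r$ is large. Hence (\ref{product}) gives the following statement with $\zeta=0$: there are $\gamma,c>0$ such that, for large $|\Lambda|$,
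\begin{equation}\label{step}
\Prob\big\{G(\Lambda)>e^{-\gamma|\Lambda|}\big\}\le\min\big\{\tfrac12,e^{-c|\Lambda|^\zeta}\big\}.
\end{equation}

Suppose that (\ref{step}) holds for some $\zeta<1$, and put $\zeta'=1/(2-\zeta)$. Divide $\Lambda$ into $r$ stretches with lengths between $n$ and $2n$, where $n=\lfloor|\Lambda|^{\zeta'}\rfloor$. By independence and the Chernoff bound, at least $r/4$ of them satisfy $G(\Lambda_i)\le e^{-\gamma n}$, except with probability $e^{-c'rn^\zeta}$. All the factors in (\ref{product}) are at most $e^{\gamma n/20}$, except with probability $Cre^{-\gamma n/20}$. Outside these two events, $G(\Lambda)\le e^{-\gamma nr/10}$.

Since $rn^\zeta$ is of order $|\Lambda|^{\zeta'}$, this proves (\ref{step}) for $\zeta'$, with new constants. The exponents $0,\frac12,\frac23,\dots$ obtained in this way tend to one.\qed

\subsection{The spectrum and the dynamics}

It remains to treat all energies simultaneously. Let $B_a$ be the stretch of the cells $a-L,\dots,a+L$.

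\begin{lemma}\label{two}
For each $\zeta\in(0,1)$ there is a $\gamma>0$ such that the following holds when $L=\lfloor|a-b|/3\rfloor$ is large. With probability at least $1-e^{-L^\zeta}$, for every $E\in I$ and every solution $\psi$ on a stretch containing $B_a\cup B_b$,
\begin{equation}\label{pair}
\|\chi_a\psi\|\,\|\chi_b\psi\|\le e^{-\gamma L}\,\|\chi_{B_a\cup B_b}\psi\|^2 .
\end{equation}
\end{lemma}
\PF Fix $\zeta'\in(\zeta,1)$, and a compact interval $I'$ which is disjoint from $\cE$ and contains $I$ in its interior. Let $\Lambda$ consist of the cells $a+1,\dots,a+L$. By (\ref{gri}),
$$
G_{B_a}(\{a\},\partial_+B_a)\le C\,G_{B_a}(\{a\},\partial_-\Lambda)\,G(\Lambda),
$$
and similarly on the left. Propositions \ref{apriori} and \ref{decay} thus show that, for each $E\in I'$,
\begin{equation}\label{good}
G_{B_a}(\{a\},\partial B_a)\le e^{-\gamma'L}
\end{equation}
with probability at least $1-\eta^2$, where $\eta=\exp(-L^{\zeta'})$. By the Fubini theorem and Markov's inequality, with probability at least $1-C\eta$ the energies in $I'$ which violate (\ref{good}) have measure at most $\eta/2$. The same holds for $B_b$.

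Assume this, and let $E\in I$ be at distance at least $2\eta$ from $\sigma(H_{B_a})$. The function $z\mapsto\chi_a(H_{B_a}-z)^{-1}\chi_{\partial B_a}$ is holomorphic and bounded by $\eta^{-1}$ in the disc $|z-E|\le\eta$. It is bounded by $e^{-\gamma'L}$ on a closed subset of the real diameter of measure at least $3\eta/2$. The harmonic measure of such a set, seen from the centre, is bounded below by an absolute constant $c>0$. By the two-constants theorem, the norm of the function at $E$ is at most $\eta^{-1}e^{-c\gamma'L}$. Now (\ref{gri}) gives (\ref{pair}). The same argument works with $b$ in place of $a$.

Thus (\ref{pair}) can fail only if $H_{B_a}$ has an eigenvalue in $I'$ within $4\eta$ of $\sigma(H_{B_b})$. These two operators are independent. By (\ref{wegner}), this event has probability at most $CL^2\eta$.\qed

We can now collect the results.

\begin{thm}\label{main}
Let $H_\omega$ be the operator {\rm(D)} or {\rm(P)}, in any dimension $d\ge2$. Let the amplitudes be independent, with a common bounded density whose support is a compact subset of $\cJ$.
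\begin{enumerate}
\item[\rm(i)] Almost surely $H_\omega$ has pure point spectrum, and each of its eigenfunctions satisfies $\|\chi_k\psi\|\le Ce^{-\gamma|k|}$ with some $C,\gamma>0$.
\item[\rm(ii)] The bound (\ref{dyn}) holds for every compact interval $I$ disjoint from the discrete set $\cE$. For eigenvalues in such an interval, the rate $\gamma$ in {\rm(i)} can be chosen non-random and depending only on $I$.
\item[\rm(iii)] Under condition {\rm(B)}, assertion {\rm(ii)} holds for every compact interval.
\end{enumerate}
\end{thm}
\PF Let $\Lambda\supset B_a\cup B_b$, and let $\psi_i$ be the orthonormal eigenfunctions of $H_\Lambda$ with eigenvalues in $I$. In the original coordinates, the kernel of $e^{-H_\Lambda}$ is dominated by a constant multiple of the free heat kernel. Hence $\sum_i\|\chi_k\psi_i\|^2\le C$ for every $k$. On the event of Lemma~\ref{two}, summation of (\ref{pair}) gives
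$$
\|\chi_aF(H_\Lambda)\chi_b\|\le CLe^{-\gamma L}
$$
for all $F$ with $|F|\le1$ supported in $I$.

This event does not depend on $\Lambda$. As $\Lambda$ exhausts the tube, the resolvents of $H_\Lambda$, extended by zero, converge strongly to that of $H_\omega$. So the bound holds for $H_\omega$ and continuous $F$. By approximation with respect to the spectral measures, it holds for all Borel $F$ with $|F|\le1$ which vanish outside the interior of $I$. On the complementary event we bound the norm by one. Since $I$ can be slightly enlarged and $\zeta<1$ is arbitrary, we obtain (\ref{dyn}).

It follows that, almost surely,
$$
\sum_b\sup_t\|\chi_be^{-itH_\omega}1_I(H_\omega)\chi_a\|^2<\infty\qquad\text{for all }a .
$$
By the RAGE theorem, see \cite[Chap.~2]{AW}, there is no continuous spectrum in $I$.

By the Borel--Cantelli lemma, almost surely (\ref{pair}) holds for $a=0$ and all large $|b|$. An eigenfunction $\psi$ with eigenvalue in $I$ has $\chi_0\psi\ne0$ by unique continuation. Therefore $\|\chi_b\psi\|\le Ce^{-\gamma|b|/3}$. This proves (ii).

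By Theorem~\ref{gap} the set $\cE$ is discrete, so it carries no continuous spectral measure, and its complement is a countable union of intervals $I$ as above. Finally, (\ref{wegner}) passes to $H_\omega$ by strong resolvent convergence and Fatou's lemma. Letting $\eta\to0$, we see that almost surely no point of $\cE$ is an eigenvalue. This proves (i). Assertion (iii) follows from the second part of Theorem~\ref{gap}.\qed

\end{document}
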